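\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\a}{\alpha}
\renewcommand{\k}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\fa}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\allowdisplaybreaks

\title{Spinodal decomposition and the subsequent curvature flow from Glauber-Kawasaki dynamics}
\author{Claude}
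\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We start the Glauber-Kawasaki dynamics in dimension $d\ge2$ from the Bernoulli measure at the unstable zero of a balanced bistable reaction term. For symmetric models with $d\le3$, two phases are known to appear along the zero set of a Gaussian field. We speed up the Glauber part by $\k\log N$, follow the system through this separation, and prove that the random interface then moves by mean curvature for all later times, in the level set sense. The flip rates need not be attractive or symmetric, and the lattice may be periodic or infinite. For $d\ge4$, the result holds under particle-hole symmetry or after a small correction of the initial density. Without this correction, no interface appears in these dimensions whenever a certain explicit constant is nonzero.
\end{abstract}

\section{Introduction}

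This paper is about the way in which the Glauber-Kawasaki dynamics leaves an unstable equilibrium. In this dynamics, particles move by the simple exclusion rule and are created and annihilated at local rates. When the initial density is the unstable zero of a bistable reaction term, the solution of the hydrodynamic equation stays constant. The fluctuations of the particle system, however, grow exponentially and finally divide the space into a sparse and a dense phase. This is called spinodal decomposition. One expects two stages: a random interface is created, and then it moves by mean curvature.

The first stage has been described for symmetric models with $d\le3$, and the second for interfaces prescribed at time zero. We derive both stages in a single limit, for general local rates and in every dimension $d\ge2$. Both have a duration of order one when the Glauber part is speeded up by a multiple of $\log N$. We also find that the expected picture can fail for $d\ge4$.

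\subsection{Known results on hydrodynamic and sharp interface limits}\label{sec:1.1}

Let $\D_N$ be either $\T_N^d=(\Z/N\Z)^d$ or $\Z^d$, and let $\D$ be $\T^d$ or $\R^d$, respectively. The two cases are treated together. We consider the Markov process $\eta^N(t)$ on $\{0,1\}^{\D_N}$ generated by $L_N=N^2L_K+KL_G$, where
\[
L_KF(\eta)=\sum_{\{x,y\}:|x-y|=1}\{F(\eta^{x,y})-F(\eta)\},\qquad
L_GF(\eta)=\sum_x c(\tau_x\eta)\{F(\eta^x)-F(\eta)\}.
\]
Here $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged, $\eta^x$ is $\eta$ with the value at $x$ flipped, and $\tau_x$ is the shift. Let $\nu_\rho$ be the Bernoulli measure of density $\rho$, and set
\[
b(\eta)=(1-2\eta_0)c(\eta),\qquad f(\rho)=E^{\nu_\rho}[b].
\]
For fixed $K$, De Masi et al.\ \cite{DFL} showed that the empirical measure $\a^N(t)=N^{-d}\sum_x\eta^N_x(t)\de_{x/N}$ is governed, as $N\to\infty$, by
\begin{equation}\label{eq:AC}
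\partial_t\rho=\De\rho+Kf(\rho),\qquad v\in\D.
\end{equation}
We write $\cS_tg$ for the solution with initial value $g:\D\to[0,1]$. We write $P_t=e^{t\De}$ both for the heat semigroup on $\D$ and for its kernel.

We call $f$ \emph{balanced bistable} if it has exactly three zeros $\a_1<\a_*<\a_2$ in $[0,1]$, and
\[
f'(\a_1)<0,\qquad f'(\a_2)<0,\qquad a:=f'(\a_*)>0,\qquad \int_{\a_1}^{\a_2}f(\rho)d\rho=0.
\]
In this case the limit $K\to\infty$ is described by the level set equation of the motion by mean curvature,
\begin{equation}\label{eq:LS}
\partial_tw=\De w-|\nabla w|^{-2}D^2w\,\nabla w\cdot\nabla w.
\end{equation}
We use the following facts from \cite{CGG}, \cite{ES}. For every bounded uniformly continuous initial value, \eqref{eq:LS} has a unique viscosity solution. The solution map preserves order and Lipschitz constants and commutes with the addition of constants. It is continuous under locally uniform convergence of uniformly bounded and uniformly Lipschitz data. The sets $\{w(t)>0\}$ and $\{w(t)<0\}$ depend only on the corresponding sets at $t=0$. The zero set agrees with the classical flow of a compact hypersurface as long as the latter exists.

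We also use the sharp interface limit of Barles and Souganidis \cite[Section 4]{BS}; see \cite{ESS}, \cite{BSS} for earlier versions. Let $g:\D\to[\a_1,\a_2]$ be uniformly continuous and independent of $K$, and let $w$ solve \eqref{eq:LS} with $w(0)=g-\a_*$. Then, as $K\to\infty$,
\begin{equation}\label{eq:BS}
\cS_tg(v)\longrightarrow
\begin{cases}
\a_2&\text{locally uniformly in }\{t>0,\ w(t,v)>0\},\\
\a_1&\text{locally uniformly in }\{t>0,\ w(t,v)<0\}.
\end{cases}
\end{equation}

\subsection{Our model and main results}

We work with $d\ge2$ under the following conditions.
\begin{itemize}
\item[(A1)] The rate $c$ is a nonnegative local function, independent of $N$.
\item[(A2)] The function $f$ is balanced bistable.
\item[(A3)] $K=\k\log N$ with a constant $\k>0$.
\item[(A4)] The initial distribution is $\nu:=\nu_{\a_*}$. Moreover, either $d\le3$, or $c(1-\eta)=c(\eta)$ for all $\eta$.
\end{itemize}

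To describe the limit, set
\[
t_*=\frac d{2a\k},\qquad \chi=\a_*(1-\a_*),\qquad \si^2=\chi+\frac{E^\nu[c]}{2a}.
\]
Let $\Psi$ be the centered Gaussian field on $\D$ with covariance $P_{2t_*}(v-v')$. On $\R^d$ this is the Bargmann-Fock field up to scaling. Let $w$ solve \eqref{eq:LS} with
\begin{equation}\label{eq:w0}
w(0,v)=\operatorname{sgn}\Psi(v)\,\min\{1,\operatorname{dist}(v,\{\Psi=0\})\},
\end{equation}
and put $\Ga_t=\{w(t)=0\}$. Let $\Phi:\R\to(\a_1,\a_2)$ be the increasing solution of $ay\Phi'(y)=f(\Phi(y))$ with $\Phi(0)=\a_*$ and $\Phi'(0)=1$. We define
\[
\rho(t,v)=\begin{cases}
\a_*,&t<t_*,\\
\Phi(\si\Psi(v)),&t=t_*,\\
\a_2,&t>t_*,\ w(t-t_*,v)>0,\\
\a_1,&t>t_*,\ w(t-t_*,v)<0.
\end{cases}
\]
For a function $g$ on $\D_N$, let $\bar g$ be the function on $\D$ equal to $g(x)$ on the cube $B_x$ of center $x/N$ and side $1/N$. We observe the coarse-grained density
\[
U(t)\equiv U^N(t)=P_{r_0}\overline{\eta^N(t)},\qquad r_0=N^{-1/2}.
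\]

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A4)}. The processes $\eta^N$ and the field $\Psi$ can be realized on one probability space so that, for every $t\ge0$ and every bounded Borel set $B\subset\D$,
\[
\lim_{N\to\infty}\int_{B\setminus\Ga_{t-t_*}}|U^N(t,v)-\rho(t,v)|\,dv=0\quad\text{in probability},
\]
where $\Ga_{t-t_*}$ is removed only if $t>t_*$.

If $\D=\T^d$ or $\D=\R^2$, then for each $t>0$ the set $\Ga_t$ has Lebesgue measure zero almost surely. In these cases $\int\fa\,d\a^N(t)\to\int\fa\,\rho(t)\,dv$ in probability for every $t\ge0$ and $\fa\in C_c(\D)$.
\end{theorem}

The next theorem deals with the rates excluded by (A4). For $d\ge3$, we define on $\Z^d$
\begin{equation}\label{eq:theta}
\theta=\int_0^\infty E^\nu\big[L_Ge^{sL_K}b\big]\,ds.
\end{equation}
The integral converges by \eqref{eq:const} below.

\begin{theorem}\label{thm:bias}
Assume {\rm(A1)--(A3)}.

{\rm(1)} In every dimension $d\ge2$, there are densities $\rho_N\to\a_*$ such that the conclusions of Theorem \ref{thm:main} hold for the processes started from $\nu_{\rho_N}$.

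{\rm(2)} Let $d\ge4$ and $\theta\ne0$, and start the process from $\nu$. Then $U^N(t)$ converges in $L^1_{\rm loc}$, in probability, to a constant. This constant is $\a_*$ for $t<2/(a\k)$. For $t>2/(a\k)$, it is $\a_2$ if $\theta>0$ and $\a_1$ if $\theta<0$.
\end{theorem}

The proofs have a probabilistic part, in Sections \ref{sec:2} and \ref{sec:3}, and a PDE part, in Section \ref{sec:4}. The guiding idea is that of Funaki and Tsunoda \cite{FT}. One lets $K$ diverge so slowly that the factor in Gronwall's inequality is a power of $N$. This factor is paid for by replacing local functions with functions of local averages, at a cost which is a negative power of $N$. The singular limit is then left to the comparison theorem.

In \cite{FT}, $K\le\de(\log N)^{1/2}$, the Gronwall factor is a small power, and the cost is measured by the relative entropy as in \cite{JM}. In our problem the factor is $e^{aKt_*}=N^{d/2}$, and the amplified quantity is the noise itself. The cost must therefore be small relative to the current size of the fluctuation. We achieve this by estimating centered moments, and by treating the mean separately.

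Let us comment on the conditions. We require neither monotonicity nor strict positivity of the rates, and $\a_1=0$ or $\a_2=1$ is allowed. The rates of \cite{FT} are included. The role of $d=4$ comes from a competition between two quantities. The noise has size $N^{-d/2}$, while the correlations created by the flips shift the density by an amount of order $\theta KN^{-2}$. Remark \ref{rem:theta} shows that every strictly positive rate can be modified arbitrarily little, without changing $f$, so that $\theta\ne0$.

The creation of the interface was studied by De Masi et al.\ \cite{DPPV} for $d=1$ and by Giacomin \cite{G94}, \cite{G95} for $d=2,3$, in a symmetric setting. The deterministic separation time and the Gaussian description of the pattern are due to these authors; see \cite{DOPT} for Kac potentials. The motion of a prescribed interface was derived by Katsoulakis and Souganidis \cite{KS} and in \cite{FT}, \cite{FMST}. The restarting of the argument after short time steps in Section \ref{sec:4} follows the spirit of \cite{KS}. Fluctuations around a flat interface and at a critical point are treated in \cite{FLS} and \cite{DL}, respectively.

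The result closest to ours is that of Hairer, L\^e and Rosati \cite{HLR}. They obtain the mean curvature flow of the Bargmann-Fock nodal set from the deterministic Allen-Cahn equation with a small random initial value. Theorem \ref{thm:main} gives this limit for the particle system, where the noise acts at all times. To our knowledge, the two stages have not been joined for this system in any dimension, and even the first stage is new for $d\ge4$ and for rates without symmetry.

Two points are left open. On $\R^d$ with $d\ge3$, we do not prove that $\Ga_t$ is a null set. For $d\ge4$ and rates without symmetry such that $\theta=0$, we do not decide whether $\rho_N=\a_*$ is admissible in Theorem \ref{thm:bias}(1).

\section{Replacement by heat kernel averages}\label{sec:2}

The probabilistic part consists of two estimates. The first holds for any initial distribution, but only over a short time. The second follows the growth of the fluctuations until just before the separation. We formulate both and prove the first in this section.

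\subsection{The two estimates}

For a random variable $X$ and a number $x>0$, both depending on $N$ and on other parameters, we write $X\prec x$ or $X=O_\prec(x)$ if
\[
\|X\|_{L^p}\le C_{p,\e}N^\e x\qquad\text{for all }p\ge1,\ \e>0.
\]
Constants may depend on $d$, $c$, $\k$, a fixed time horizon $T$, and the cardinality of the sets $A$ below. They are uniform in times, positions, test functions and the initial density. Note that $K\prec1$. We fix
\[
\La=\max_{[0,1]}|f'|,\qquad \de=\frac a{8\La}\le\frac18,\qquad h_*=\frac\de{a\k},\qquad t_1=t_*-h_*,
\]
so that $e^{aKh_*}=N^\de$ and $e^{2\La Kh_*}=N^{1/4}$.

\begin{theorem}\label{thm:short}
Uniformly in the initial distribution, in $t\ge0$ and in $0\le h\le2h_*$,
\[
U(t+h,v)-\cS_hU(t)(v)\prec N^{-1/4}.
\]
\end{theorem}

Let $E_p=L^p(\D,e^{-|v|}dv)$, where the weight is omitted on the torus.

\begin{theorem}\label{thm:lin}
In each of the following two cases, there are deterministic times $t_N$ such that $U(t,v)-\a_*\prec N^{-2\de/3}$ for $t\le t_N$, and
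\[
\psi_N:=N^\de\{U(t_N)-\a_*\}
\]
converges in law in $E_p$, for every $p\ge2$, to a field $\psi$.

{\rm(1)} Under {\rm(A1)--(A4)}, or under {\rm(A1)--(A3)} with suitable initial densities $\rho_N\to\a_*$, we have $t_N=t_1$ for large $N$, and $\psi$ is centered Gaussian with covariance $\si^2P_{2t_1}(v-v')$.

{\rm(2)} Under the assumptions of Theorem \ref{thm:bias}{\rm(2)}, we have $t_N\to2/(a\k)-h_*$ and $\psi\equiv\operatorname{sgn}\theta$.
\end{theorem}

\subsection{Polynomials and the stirring process}

Set $\om_x=\eta_x-\a_*$ and $\om_A=\prod_{x\in A}\om_x$. A \emph{polynomial} of degree at most $n$ is a function $W=\sum_{|A|\le n}\hat W(A)\om_A$ whose \emph{mass} $\sum_A|\hat W(A)|$ is finite. The mass bounds $\sup|W|$, and the constant term is $\hat W(\emptyset)=E^\nu[W]$. Since $f(\rho)=\sum_A\hat b(A)(\rho-\a_*)^{|A|}$, we can write
\begin{equation}\label{eq:b}
b=\sum_y\hat b(\{y\})\om_y+V,\qquad \sum_y\hat b(\{y\})=a,
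\end{equation}
where $V$ is a finite combination of monomials of degree at least $2$. We have
\begin{equation}\label{eq:LG}
L_G\om_A=\sum_{x\in A}\om_{A\setminus\{x\}}\,b(\tau_x\eta),\qquad \om_x^2=(1-2\a_*)\om_x+\chi.
\end{equation}
Hence $L_G$ raises the degree by at most a constant $n_0$, and multiplies the mass by at most a constant depending on the degree.

Let $p_h(x)$ be the transition probability of the random walk on $\D_N$ with rate $N^2$ to each neighbor. For $h\le T$, a unit vector $e$ and $v\in B_x$, the standard bounds and the local limit theorem give
\begin{gather}
p_h(x)\le C(1+N^2h)^{-d/2},\qquad \sum_y|p_h(y+e)-p_h(y)|\le C(1+N^2h)^{-1/2},\label{eq:hk}\\
|P_h\bar g(v)-p_h*g(x)|\le C(1+N^2h)^{-1/2}\sup|g|.\label{eq:llt}
\end{gather}

Put $S_h=e^{hN^2L_K}$. For $A=\{x_1,\dots,x_n\}$, let $Y^1_h,\dots,Y^n_h$ be stirring particles started from $x_1,\dots,x_n$. This means that the contents of each bond are exchanged at rate $N^2$. Let $q_h$ be their joint law. By duality,
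\[
S_h\om_A=\sum_{\mathbf y}q_h(\mathbf y)\,\om_{y_1}\cdots\om_{y_n}.
\]
We compare $q_h$ with $q^0_h(\mathbf y)=\prod_ip_h(y_i-x_i)$. Comparisons of this kind are classical in the correlation function method \cite{DP}, and we include the short proof of the version we need.

\begin{lem}\label{lem:stir}
Let $h\le T$ and $\ell_h=\log(2+N^2h)/(1+N^2h)$.

{\rm(1)} For fixed $R$ and $i\ne j$, $P(|Y^i_h-Y^j_h|\le R)\le C(1+N^2h)^{-d/2}$.

{\rm(2)} $\sum_{\mathbf y}|q_h(\mathbf y)-q_h^0(\mathbf y)|\le C\ell_h$.

{\rm(3)} The polynomial $S_h\om_A-\prod_{x\in A}(p_h*\om)(x)$ has degree at most $n$ and mass at most $C\ell_h$. Its constant term is $O((1+N^2h)^{-d/2})$.
\end{lem}

\begin{proof}
The set $\{Y^i_h,Y^j_h\}$ is a symmetric exclusion process. By Liggett's inequality \cite[Proposition VIII.1.7]{L}, it equals $\{y,y'\}$ with probability at most $\pi(y)\pi(y')$, where $\pi=p_h(\cdot-x_i)+p_h(\cdot-x_j)$. Summing over $|y-y'|\le R$ and using \eqref{eq:hk} gives (1).

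At a point $\mathbf y$ with distinct coordinates, the generators of the independent walks and of the stirring particles differ only through adjacent pairs $y_i=y$, $y_j=y'$. On a function $G$, with only these two coordinates displayed, such a pair contributes
\[
N^2\{G(y,y)+G(y',y')-G(y,y')-G(y',y)\}.
\]
Suppose that $G$ is obtained from a function bounded by $1$ by running the independent walks for time $h-s$. Then this mixed difference is at most $CN^2(1+N^2(h-s))^{-1}$ by \eqref{eq:hk}. Duhamel's formula and (1) therefore bound the sum in (2) by
\[
CN^2\int_0^h(1+N^2s)^{-1}(1+N^2(h-s))^{-1}ds\le C\ell_h.
\]

The product in (3) is $\sum_{\mathbf y}q_h^0(\mathbf y)\om_{y_1}\cdots\om_{y_n}$. Only tuples with a repeated coordinate produce a constant term, and their total weight is $O((1+N^2h)^{-d/2})$. Thus (3) follows from (2) and \eqref{eq:LG}.
\end{proof}

By \eqref{eq:LG}, $E^\nu[L_G\om_A]$ vanishes if $|A|=1$, and also if the diameter of $A$ exceeds a constant. Lemma \ref{lem:stir}(1) then shows that, for every $A$,
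\begin{equation}\label{eq:const}
|E^\nu[L_GS_h\om_A]|\le C(1+N^2h)^{-d/2}.
\end{equation}
On $\Z^d$, this holds for all $h\ge0$.

\subsection{The cost of the replacement}

For a function $\fa$ on $\D_N$, set
\[
|\fa|_q=\Big(N^{-d}\sum_x|\fa(x)|^q\Big)^{1/q},\qquad |\fa|_*=|\fa|_1+|\fa|_2.
\]
These norms do not increase under convolution with $p_h$. For a polynomial $W$, we write
\[
\lan W(t),\fa\ran=N^{-d}\sum_x\fa(x)W(\tau_x\eta^N(t)).
\]
Let $\cF_t$ be the natural filtration, and put $[X]=X-E[X]$. We will use the Burkholder inequality in the following form: the $L^p$ norm of a martingale is at most $C_p$ times the sum of deterministic bounds on its jumps and on the square root of its predictable quadratic variation.

\begin{lem}\label{lem:repl}
For $t\ge0$, $h\le T$ and $|\fa|_*<\infty$,
\begin{equation}\label{eq:repl}
\lan\om_A(t+h),\fa\ran=\lan S_h\om_A(t),\fa\ran+K\int_0^h\lan L_GS_s\om_A(t+h-s),\fa\ran\,ds+M,
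\end{equation}
where $E[M|\cF_t]=0$ and $M\prec N^{-d/2}|\fa|_2$. If the initial distribution is a product measure, then also $[\lan S_h\om_A(0),\fa\ran]\prec N^{-d/2}|\fa|_2$.
\end{lem}

\begin{proof}
The identity is Dynkin's formula. To estimate $M$, we bound the jumps of $F_s(\eta)=N^{-d}\sum_x\fa(x)S_s\om_A(\tau_x\eta)$.

A flip at $y$ changes $S_s\om_A$ by at most $J(y)=\sum_iP(Y^i_s=y)$, and $\sum_yJ(y)=n$. Young's convolution inequality gives
\begin{equation}\label{eq:flip}
\sum_y\sup_\eta|F_s(\eta^y)-F_s(\eta)|^2\le CN^{-d}|\fa|_2^2.
\end{equation}

An exchange of $y$ and $y+e$ does not affect the monomials which contain both sites or neither. It therefore changes $S_s\om_A$ by at most
\[
I(y)=\sum_i\sum_{\mathbf y:\,y_i=y}|q_s(\mathbf y)-q_s(\mathbf y^{i,e})|,
\]
where $\mathbf y^{i,e}$ is $\mathbf y$ with $y_i$ replaced by $y_i+e$. By Lemma \ref{lem:stir}(2) and \eqref{eq:hk}, $\sum_yI(y)\le C(1+N^2s)^{-1/2}$. Using Young's inequality again,
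\[
\sum_{y,e}\sup_\eta|F_s(\eta^{y,y+e})-F_s(\eta)|^2\le CN^{-d}|\fa|_2^2(1+N^2s)^{-1}.
\]

We multiply these two bounds by the rates $CK$ and $N^2$ and integrate in $s$. The predictable quadratic variation of $M$ is then at most $CN^{-d}|\fa|_2^2\log N$, and its jumps are at most $CN^{-d/2}|\fa|_2$. This proves the bound on $M$. The last assertion follows from \eqref{eq:flip} and the bounded differences inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:short}}

By the Markov property, we may take $t=0$. Put $u(s)=p_{r_0}*\eta^N(s)$. The test function $N^dp_{h}(x-\cdot)$ has $|\cdot|_1=1$ and $|\cdot|_2\le Ch^{-d/4}$. Moreover, $N^{-d/2}r_0^{-d/4}\le N^{-3/4}$. Lemma \ref{lem:repl} with $A=\{0\}$ thus gives
\[
u(h,x)=p_h*u(0)(x)+K\int_0^h\lan b(s),\fa_s\ran\,ds+O_\prec(N^{-3/4}),\qquad \fa_s=N^dp_{r_0+h-s}(x-\cdot).
\]
By Lemma \ref{lem:stir}(3) and \eqref{eq:hk}, $S_{r_0}b=f(p_{r_0}*\eta(0))+O(N^{-3/4})$ uniformly in $\eta$, where $p_{r_0}*\eta(0)$ is the value at the origin. For $s\ge r_0$, we apply Lemma \ref{lem:repl} on $[s-r_0,s]$ and obtain
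\[
\lan b(s),\fa_s\ran=p_{r_0+h-s}*f(u(s-r_0))(x)+O(Kr_0)+O_\prec(N^{-3/4}).
\]
After a shift of the time variable by $r_0$, this shows that $u$ solves the discretized hydrodynamic equation up to a small error:
\[
u(h)=p_h*u(0)+K\int_0^hp_{h-s}*f(u(s))\,ds+O_\prec(N^{-1/2}).
\]
By \eqref{eq:llt}, the same identity holds with $u$ and $p$ replaced by $U$ and $P$. Subtract the integral equation for $\cS_hU(0)$, and apply Gronwall's inequality to $\sup_v\|U(h,v)-\cS_hU(0)(v)\|_{L^p}$. The result is a bound $C_{p,\e}N^{\e-1/2}e^{\La Kh}$. Since $e^{\La Kh}\le N^{1/4}$, the theorem follows. \qed

\section{Proof of Theorem \ref{thm:lin}}\label{sec:3}

In this section the initial distribution is $\nu_{\rho_0}$ with $|\rho_0-\a_*|\le N^{-\de}$, and all estimates are uniform in $\rho_0$. The law of $\eta^N(t)$ is invariant under shifts. We set
\[
m(t)=E[\om_0(t)],\qquad m^*(t)=\sup_{s\le t}|m(s)|,\qquad \la(t)=N^{-d/2}e^{aKt},
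\]
and
\[
t_N=t_1\wedge\inf\{t\ge0:|m(t)|\ge N^{-\de}\}.
\]
Since $\la(t_1)=N^{-\de}$, both $|m|$ and $\la$ are at most $N^{-\de}$ on $[0,t_N]$. The replacement will be made over the time
\[
r=N^{-\de/(d+2)}.
\]
It satisfies $r\ge N^{-1/32}$, $\ell_r\le r$ for large $N$, and $r^{-d/2}N^{-\de/2}=r$.

For a fixed $\bar t\ge0$, we first argue under the a priori bound
\begin{equation}\label{eq:H}
U(t,v)-\a_*\prec N^{-2\de/3},\qquad t\le\bar t\wedge t_N.\tag{H$_{\bar t}$}
\end{equation}
It is removed in Section \ref{sec:3.3}.

\subsection{Estimate on the fluctuations}

Let $M_x(t)=\eta^N_x(t)-\eta^N_x(0)-\int_0^tL_N\eta_x(s)ds$, and define
\[
\zeta_t(\fa)=N^{-d/2}\sum_x\Big\{(p_t*\fa)(x)\,[\eta^N_x(0)]+\int_0^te^{-aKs}(p_{t-s}*\fa)(x)\,dM_x(s)\Big\}.
\]
Write $\fa_s=p_{t-s}*\fa$. The flips contribute
\begin{equation}\label{eq:QG}
K\int_0^te^{-2aKs}\lan c(s),\fa_s^2\ran\,ds
\end{equation}
to the predictable quadratic variation of the stochastic integral. The exchanges contribute at most
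\begin{equation}\label{eq:QK}
\int_0^te^{-2aKs}N^{2-d}\sum_{\{x,y\}:|x-y|=1}(\fa_s(x)-\fa_s(y))^2\,ds.
\end{equation}
Both are at most $C|\fa|_2^2$, the second by the energy identity for the discrete heat equation. The jumps are at most $C|\fa|_2$. Together with the independence at time zero, this gives
\begin{equation}\label{eq:zeta}
\|\zeta_t(\fa)\|_{L^p}\le C_p|\fa|_2.
\end{equation}
Dynkin's formula yields
\begin{equation}\label{eq:duh}
e^{-aKt}[\lan\om_0(t),\fa\ran]=N^{-d/2}\zeta_t(\fa)+K\int_0^te^{-aKs}[\lan(b-a\om_0)(s),\fa_s\ran]\,ds.
\end{equation}

\begin{prop}\label{prop:fl}
Assume \eqref{eq:H}. For $t\le\bar t\wedge t_N$, $|\fa|_*\le1$ and $A\ne\emptyset$,
\begin{gather}
[\lan\om_A(t),\fa\ran]\prec\la(t),\label{eq:fl1}\\
[\lan\om_0(t),\fa\ran]=\la(t)\{\zeta_t(\fa)+O_\prec(r^{1/2})\}.\label{eq:fl2}
\end{gather}
\end{prop}

\begin{proof}
Fix $p\ge2$ and $\e>0$. Let $X_1(t)$ be the supremum of $\|[\lan\om_A(s),\fa\ran]\|_{L^p}$ over $s\le t$, $|\fa|_*\le1$ and $|A|=1$. For $n\ge2$, let $X_n(t)$ be the same supremum with $2\le|A|\le n$. All these quantities are at most $2$.

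We first reduce the higher degrees to degree one. Put $z=p_r*\om(s)$ with $s\le t$, so that $E[z(x)]=m(s)$ and
\begin{equation}\label{eq:z}
\|[z(x)]\|_{L^p}\le Cr^{-d/4}X_1(t).
\end{equation}
Since $r\ge r_0$, \eqref{eq:H} and \eqref{eq:llt} give $z(x)\prec N^{-2\de/3}$. Thus $|z(x)|\le N^{-\de/2}$ outside an event whose probability is smaller than any power of $N$. For $2\le|A|\le n$, we replace the factors of $\prod_{x\in A}z(x)$ by $m(s)$ one at a time. At every step at least one other factor is present, and hence
\[
\Big\|\prod_{x\in A}z(x)-m(s)^{|A|}\Big\|_{L^p}\le CN^{-\de/2}r^{-d/4}X_1(t)+CN^{-d}\le CrX_1(t)+CN^{-d}.
\]
Constants disappear under centering. Lemma \ref{lem:stir}(3) therefore shows that
\begin{equation}\label{eq:Sr}
\|[\lan S_r\om_A(s),\fa\ran]\|_{L^p}\le Cr\{X_1(t)+X_n(t)\}+CN^{-d}.
\end{equation}

To estimate $\lan\om_A(s),\fa\ran$, we use Lemma \ref{lem:repl} on $[s-r,s]$ together with \eqref{eq:Sr} if $s\ge r$. If $s<r$, we use that lemma on $[0,s]$, including its last assertion. In either case the integrand in \eqref{eq:repl} has bounded mass and degree at most $n+n_0$. We obtain
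\[
X_n(t)\le CN^{\e-d/2}+CKr\{X_1(t)+X_{n+n_0}(t)\}.
\]
We iterate this $k$ times, where $k$ is a constant such that $(Kr)^k\le N^{-d}$ for large $N$. This gives
\begin{equation}\label{eq:Xn}
X_n(t)\le CN^{\e-d/2}+CKrX_1(t).
\end{equation}

Next, let $x(t)$ be the supremum of $e^{-aKs}\|[\lan\om_0(s),\fa\ran]\|_{L^p}$ over $s\le t$ and $|\fa|_*\le1$. Then $X_1(s)\le e^{aKs}x(t)$ for $s\le t$. By \eqref{eq:b},
\[
b-a\om_0=V+\sum_y\hat b(\{y\})(\om_y-\om_0).
\]
Tested against $\fa_s$, the last sum becomes $\lan\om_0(s),\tilde\fa_s\ran$, where $|\tilde\fa_s|_*\le C(1+N^2(t-s))^{-1/2}$ by \eqref{eq:hk}. Its contribution to \eqref{eq:duh} is thus at most $CKN^{-1}x(t)$ in $L^p$. We estimate the contribution of $V$ by \eqref{eq:Xn}, and use \eqref{eq:zeta}. This yields
\[
x(t)\le CN^{\e-d/2}+C(K^2r+KN^{-1})x(t).
\]
The last term can be absorbed, so that $x(t)\le CN^{\e-d/2}$. With \eqref{eq:Xn}, this proves \eqref{eq:fl1}.

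For \eqref{eq:fl2}, it remains to improve the bound on $\int_0^tW(s)ds$, where
\[
W(s)=e^{-aKs}[\lan V(s),\fa_s\ran]\prec N^{-d/2}.
\]
The interval $[0,r]$ contributes $O_\prec(rN^{-d/2})$. For $s\ge r$, take the conditional expectation in \eqref{eq:repl}, which removes $M$. Then \eqref{eq:Sr} and \eqref{eq:fl1} give
\[
E[W(s)|\cF_{s-r}]\prec rN^{-d/2}.
\]
Put $D(s)=W(s)-E[W(s)|\cF_{s-r}]$ for $s\in[r,t]$, and $D(s)=0$ otherwise. For each $s\in[0,r)$, the sequence $(D(s+jr))_j$ consists of $O(1/r)$ martingale differences, each of which is $O_\prec(N^{-d/2})$. By the Burkholder and Minkowski inequalities,
\[
\int_0^tD(s)ds=\int_0^r\sum_jD(s+jr)\,ds\prec r^{1/2}N^{-d/2}.
\]
Inserting these bounds in \eqref{eq:duh} proves \eqref{eq:fl2}.
\end{proof}

\subsection{Estimate on the mean}

By shift invariance and \eqref{eq:b}, the mean satisfies
\begin{equation}\label{eq:m}
m'(t)=K\{am(t)+E[V(t)]\}.
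\end{equation}

\begin{prop}\label{prop:mean}
Assume \eqref{eq:H}. For $t\le\bar t\wedge t_N$ and $|A|\ge2$,
\begin{equation}\label{eq:mean1}
E[\om_A(t)]\prec N^{-2}+(N^2r)^{-d/2}+r\{m^*(t)+\la(t)\}.
\end{equation}
If $d\ge4$ and $t\ge r$, then moreover
\begin{equation}\label{eq:mean2}
E[V(t)]=KN^{-2}(\theta+o(1))+O_\prec\big(r\{m^*(t)+\la(t)\}\big).
\end{equation}
\end{prop}

\begin{proof}
Let $Z_n(t)$ be the supremum of $|E[\om_A(s)]|$ over $s\le t$ and $2\le|A|\le n$. With $z=p_r*\om(s)$ and $s\le t$ as before, \eqref{eq:z} and \eqref{eq:fl1} give
\[
\Big|E\Big[\prod_{x\in A}z(x)\Big]\Big|\le E[z(0)^2]\prec m^*(t)^2+r^{-d/2}\la(t)^2\le r\{m^*(t)+\la(t)\}.
\]
For $t\ge r$, take the expectation in \eqref{eq:repl} on $[t-r,t]$ and use Lemma \ref{lem:stir}(3). Separating the constant terms of the polynomials from the other terms, we find
\begin{align}\label{eq:mean3}
E[\om_A(t)]={}&K\int_0^rE^\nu[L_GS_s\om_A]\,ds+O((N^2r)^{-d/2})\\
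&+O_\prec\big(r\{m^*(t)+\la(t)\}\big)+O\big(KrZ_{n+n_0}(t)\big).\notag
\end{align}
For $t<r$, the same formula holds with the integral taken over $[0,t]$, because $|E[S_t\om_A(0)]|=|m(0)|^{|A|}\le rm^*(t)$. By \eqref{eq:const}, the first term is $O_\prec(N^{-2})$. Taking the supremum and iterating in $n$ as for \eqref{eq:Xn}, we obtain \eqref{eq:mean1}.

Now let $d\ge4$, so that $(N^2r)^{-d/2}\le rN^{-2}$. We apply \eqref{eq:mean3} to the monomials of $V$ and bound $Z_{n+n_0}$ by \eqref{eq:mean1}. The linear part of $b$ does not contribute to $E^\nu[L_Ge^{sL_K}b]$. The leading term is therefore
\[
KN^{-2}\int_0^{N^2r}E^\nu[L_Ge^{sL_K}b]\,ds.
\]
For each fixed $s$, the integrand on $\T^d_N$ converges to the one on $\Z^d$. It is dominated by $C(1+s)^{-d/2}$, by \eqref{eq:const}. Hence the integral tends to $\theta$, which gives \eqref{eq:mean2}.
\end{proof}

\subsection{Removal of the a priori bound}\label{sec:3.3}

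Here we use Lemma \ref{lem:growth} below, which is a deterministic estimate on \eqref{eq:AC}. Put $h_1=h_*/12$, so that $e^{aKh_1}=N^{\de/12}$. Let $\fa_v$ be defined by
\[
\fa_v(x)=N^d\int_{B_x}P_{h_1+r_0}(v-v')\,dv'.
\]
Then $P_{h_1}(U(t)-\a_*)(v)=\lan\om_0(t),\fa_v\ran$. The norms $|\fa_v|_*$ and $|\nabla_v\fa_v|_*$ are bounded.

\begin{lem}\label{lem:boot}
The bound \eqref{eq:H} holds for every $\bar t$. Moreover, for $h_1\le t\le t_N$,
\begin{equation}\label{eq:U}
U(t,v)-\a_*=m(t)+\la(t)\{\zeta_{t-h_1}(\fa_v)+O_\prec(r^{1/2})\}+O_\prec(N^{-7\de/6}).
\end{equation}
\end{lem}

\begin{proof}
Theorem \ref{thm:short} and \eqref{eq:g1} show that a bound $U(t)-\a_*\prec\gamma$, uniform in $v$, implies
\begin{equation}\label{eq:step}
U(t+h)-\a_*\prec N^{\de/12}\gamma+N^{-1/4},\qquad h\le h_1.
\end{equation}
By independence, $U(0)-\a_*\prec N^{-\de}$. Hence $U(t)-\a_*\prec N^{-11\de/12}$ for $t\le h_1$.

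Assume \eqref{eq:H}, and let $h_1\le t\le\bar t\wedge t_N$. By Theorem \ref{thm:short} and \eqref{eq:g2},
\[
U(t,v)-\a_*=e^{aKh_1}\lan\om_0(t-h_1),\fa_v\ran+O_\prec\big(N^{\de/6-4\de/3}+N^{-1/4}\big).
\]
The expectation of the left hand side is $m(t)$. Centering this identity and using \eqref{eq:fl2}, we obtain \eqref{eq:U}.

In particular, $U(t)-\a_*\prec N^{-11\de/12}$ for all $t\le\bar t\wedge t_N$. By \eqref{eq:step}, the bound $N^{-5\de/6}$ then holds for a further time $h_1$. Thus (H$_{\bar t}$) implies (H$_{\bar t+h_1}$). A fixed number of such steps reaches $t_1$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:lin}}

We first determine $t_N$ and $m(t_N)$. Put $y(t)=e^{-aKt}m(t)$, and let $y^*$ be the supremum of $|y|$ on $[0,t_N]$. If $\rho_0=\a_*$, then \eqref{eq:m} and \eqref{eq:mean1} give
\[
y^*\prec N^{-2}+(N^2r)^{-d/2}+ry^*+rN^{-d/2}.
\]
The term $ry^*$ can be absorbed, so that
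\begin{equation}\label{eq:ystar}
y^*\prec N^{-2}+(N^2r)^{-d/2}+rN^{-d/2}.
\end{equation}

Assume (A4). If $c(1-\eta)=c(\eta)$, then $\a_*=1/2$ and $m\equiv0$. If $d\le3$, then \eqref{eq:ystar} gives $y^*\prec rN^{-d/2}$, that is, $m(t)\prec r\la(t)$. In both cases,
\begin{equation}\label{eq:nobias}
t_N=t_1\quad\text{for large }N,\qquad N^\de m(t_1)\to0.
\end{equation}

For general rates, we obtain \eqref{eq:nobias} by choosing $\rho_0$. Suppose that $|m(t_N)|=N^{-\de}$. Then $E[V(t_N)]=o(N^{-\de})$ by \eqref{eq:mean1}, and $m'(t_N)$ has the sign of $m(t_N)$ by \eqref{eq:m}. For fixed $N$, the function $m$ is jointly continuous in $(\rho_0,t)$. The transversality just shown therefore implies that $t_N$, and hence $m(t_N)$, depends continuously on $\rho_0$ when $N$ is large. At $\rho_0=\a_*\pm N^{-\de}$, we have $m(t_N)=\pm N^{-\de}$. So $m(t_N)=0$ for some intermediate value $\rho_0=\rho_N$. For this value, $t_N=t_1$ and \eqref{eq:nobias} holds.

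In case (2), \eqref{eq:ystar} gives $y^*\prec N^{-2}$. We insert \eqref{eq:mean2} in \eqref{eq:m}, using \eqref{eq:mean1} on $[0,r]$, and find
\[
y(t)=KN^{-2}\Big\{\frac\theta a(1-e^{-aKt})+o(1)\Big\},\qquad t\le t_N.
\]
Since $KN^{-2}/N^{-d/2}\to\infty$ for $d\ge4$, it follows that $t_N<t_1$ for large $N$, and
\[
m(t_N)=N^{-\de}\operatorname{sgn}\theta,\qquad t_N\to\frac{2-\de}{a\k},\qquad N^\de\la(t_N)\to0.
\]
Now \eqref{eq:U} and \eqref{eq:zeta} prove (2).

In case (1), \eqref{eq:U} and \eqref{eq:nobias} show that $\psi_N(v)-\zeta_{t_1-h_1}(\fa_v)$ tends to zero in every $L^p$, uniformly in $v$. By \eqref{eq:zeta}, the field $v\mapsto\zeta_{t_1-h_1}(\fa_v)$ and its gradient have bounded moments of all orders. This field is therefore tight in $E_p$.

It remains to identify its finite dimensional distributions. Let $\fa$ be a fixed linear combination of the $\fa_v$, and let $\phi$ be the same combination of the functions $P_{t_1}(v-\cdot)$. The part of $\zeta_{t_1-h_1}(\fa)$ coming from time zero is a sum of independent variables, and is asymptotically Gaussian with variance $\chi\int\phi^2$. For the stochastic integral, the jumps are $O(N^{-d/2})$, and \eqref{eq:QK} is $O(1/K)$ because $\fa$ is macroscopically smooth. In \eqref{eq:QG}, we may replace $c(s)$ by its constant term $E^\nu[c]$, by \eqref{eq:fl1}, \eqref{eq:mean1} and $|m|\le N^{-\de}$. The weight $Ke^{-2aKs}ds$ concentrates at $s=0$ with total mass $1/(2a)$. Hence \eqref{eq:QG} converges in probability to $(2a)^{-1}E^\nu[c]\int\phi^2$.

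By the martingale central limit theorem, applied conditionally on $\cF_0$, the two parts are asymptotically independent Gaussian variables. Their total variance is $\si^2\int\phi^2$. This proves (1). \qed

\begin{rem}\label{rem:theta}\rm
Let $d\ge3$ and $c>0$. Write $c=c^+(1-\eta_0)+c^-\eta_0$ with $c^\pm$ independent of $\eta_0$, and set $c_1=(1-\a_*)c^+-\a_*c^-$ and $c_2=c^++c^-$. Then $b=c_1-c_2\om_0$, and
\[
E^\nu[L_GW]=\chi^{-1}\sum_xE^\nu[c_1(\tau_x\eta)\om_xW].
\]
For $y,y'\ne0$, add $\e\a_*(\om_y-\om_{y'})$ to $c^+$ and $\e(1-\a_*)(\om_y-\om_{y'})$ to $c^-$. This leaves $f$ and $c_1$ unchanged, and changes $\theta$ by $-\e\chi\{G(y)-G(y')\}$. Here
\[
G(y)=\int_0^\infty E_y[k(D_s)]ds,\qquad k(z)=\hat c_1(\{z\})+\hat c_1(\{-z\}),
\]
and $D_s$ is the difference of two stirring particles with rate one. The generator of $D_s$ maps $G$ to $-k$, and $\sum_zk(z)=2(a+E^\nu[c_2])>0$. Thus $G$ is not constant, and $\theta\ne0$ can be achieved with arbitrarily small $\e$.
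\end{rem}

\section{Motion by mean curvature after the separation}\label{sec:4}

We now turn to \eqref{eq:AC}. We prove the estimate used in Section \ref{sec:3.3}, describe the creation of the interface, and combine these results with Theorems \ref{thm:short} and \ref{thm:lin}. We will repeatedly use the comparison theorem and its consequence
\begin{equation}\label{eq:lip}
|\cS_hg-\cS_hg'|\le e^{\La Kh}P_h|g-g'|.
\end{equation}

\subsection{Estimates on the solutions of the Allen-Cahn equation}

\begin{lem}\label{lem:growth}
There exist $p_0\ge2$ and $C>0$, depending only on $f$, with the following property. For $p\ge p_0$ and continuous $g:\D\to[0,1]$, the function $y(t)=\cS_tg-\a_*$ satisfies
\begin{gather}
|y(t)|\le Ce^{aKt}\big(P_t|y(0)|^p\big)^{1/p},\label{eq:g1}\\
|y(t)-e^{aKt}P_ty(0)|\le Ce^{2aKt}\big(P_t|y(0)|^p\big)^{2/p}.\label{eq:g2}
\end{gather}
\end{lem}

\begin{proof}
Choose $\beta>0$ such that $|f(\a_*+y)-ay|\le a\beta y^2$ for $\a_*+y\in[0,1]$. Set
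\[
\Theta(y)=\Big(\frac{|y|}{1+\beta|y|}\Big)^p.
\]
For $p\ge p_0:=2+2\beta$, this function is $C^2$ and convex on $[-1,1]$, since $\Theta''$ has the sign of $p-1-2\beta|y|$ for $y\ne0$. It also satisfies $\Theta'(y)f(\a_*+y)\le pa\Theta(y)$. Hence
\[
(\partial_t-\De)\Theta(y)\le paK\Theta(y),
\]
which gives \eqref{eq:g1}. By Duhamel's formula, the left hand side of \eqref{eq:g2} is at most
\[
a\beta K\int_0^te^{aK(t-s)}P_{t-s}\,y(s)^2\,ds.
\]
By \eqref{eq:g1} and Jensen's inequality, $P_{t-s}\,y(s)^2\le Ce^{2aKs}(P_t|y(0)|^p)^{2/p}$. Integration in $s$ gives \eqref{eq:g2}.
\end{proof}

The next lemma is a localized form of \eqref{eq:BS}, which allows the initial values to depend on $N$.

\begin{lem}\label{lem:prop}
Let $w$ solve \eqref{eq:LS} with a bounded Lipschitz initial value, and let $Q'$ be a compact subset of $\{t>0,\ w>0\}$. There is a compact set $Q\subset\{w(0)>0\}$ with the following property. If $g_N:\D\to[\a_1,\a_2]$ and $\liminf_N\inf_Qg_N>\a_*$, then $\cS_tg_N(v)\to\a_2$ uniformly on $Q'$. The analogous statement holds for $\{w<0\}$ and $\a_1$.
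\end{lem}

\begin{proof}
Let $\tilde w$ solve \eqref{eq:LS} with
\[
\tilde w(0,v)=\max\big\{\min\{w(0,v)-\e,\ R-|v|\},\ -1-\sup|w(0)|\big\},
\]
where $R-|v|$ is omitted on the torus. As $\e\to0$ and $R\to\infty$, $\tilde w$ converges to $w$ locally uniformly. We can thus fix $\e$ and $R$ such that $\tilde w>\e$ on $Q'$. Put $Q=\{\tilde w(0)\ge0\}$.

Suppose that $g_N\ge\a_*+\gamma$ on $Q$ for some $\gamma\in(0,\a_2-\a_*)$ and all large $N$. Choose a continuous nondecreasing function $H\le\a_*+\gamma$ which equals $\a_1$ on $(-\infty,0]$, and such that $H(y)-\a_*$ has the sign of $y-\e$. Then $g_N\ge g:=H(\tilde w(0))$. By \eqref{eq:BS}, $\cS_tg\to\a_2$ locally uniformly in $\{t>0,\ \tilde w>\e\}$. The comparison theorem gives the conclusion.
\end{proof}

\subsection{Creation of the interface}

\begin{prop}\label{prop:gen}
Let $\psi_N\to\psi$ in $E_p$ with $p\ge p_0$, and suppose that the functions $g_N=\a_*+N^{-\de}\psi_N$ are continuous with values in $[\a_1,\a_2]$. Put $\tilde\Psi=P_{h_*}\psi$, and let $w$ be defined by \eqref{eq:LS} and \eqref{eq:w0} with $\tilde\Psi$ in place of $\Psi$. Then the following hold.

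{\rm(1)} $\cS_hg_N\to\a_*$ in $E_p$, uniformly for $h$ in compact subsets of $[0,h_*)$.

{\rm(2)} $\cS_{h_*}g_N\to\Phi(\tilde\Psi)$ locally uniformly.

{\rm(3)} $\cS_{h_*+t}\,g_N$ converges to $\a_2$ locally uniformly in $\{t>0,\ w>0\}$, and to $\a_1$ locally uniformly in $\{t>0,\ w<0\}$.
\end{prop}

\begin{proof}
The operators $P_h$, $h\le h_*$, are uniformly bounded on $E_1$, and $N^{-\de}=e^{-aKh_*}$. So (1) follows from \eqref{eq:g1}.

Let $B$ be a ball. For $h\in[h_*/2,h_*]$ and $v\in B$, the kernel $P_h(v-v')$ is at most $C_Be^{-|v'|}$. Thus $P_h|\psi_N|^p$ is bounded on $B$, and $P_h\psi_N\to\tilde\Psi$ uniformly on $B$ as $N\to\infty$ and $h\to h_*$. For every fixed $s>0$, \eqref{eq:g2} therefore gives
\[
\limsup_{N\to\infty}\ \sup_B\big|\cS_{h_*-s/K}\,g_N-\a_*-e^{-as}\tilde\Psi\big|\le C_Be^{-2as}.
\]
Recall that $\Phi(y)=\a_*+y+O(y^2)$. Given $\e>0$, we can therefore fix $s$ so large that, for all large $N$,
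\begin{equation}\label{eq:sand}
\Phi(e^{-as}(\tilde\Psi-\e))\le\cS_{h_*-s/K}\,g_N\le\Phi(e^{-as}(\tilde\Psi+\e))\qquad\text{on }B.
\end{equation}

The flow of $\dot\rho=f(\rho)$ maps $\Phi(y)$ to $\Phi(e^{as}y)$ in time $s$. Apply \eqref{eq:lip} with $h=s/K$ and a constant $g'$. This shows that $\cS_{s/K}g$ converges to the image of $g$ under that flow, locally uniformly on any open set where $g$ is continuous. We extend the two bounds in \eqref{eq:sand} by $\a_1$ and $\a_2$, respectively, outside $B$. By comparison, $\cS_{h_*}g_N$ then lies between $\Phi(\tilde\Psi\mp\e)+o(1)$ on compact subsets of the interior of $B$. This proves (2).

For (3), take a compact subset of $\{t>0,\ w>0\}$ and a compact neighborhood $Q'$ of it in the same set. Let $Q\subset\{\tilde\Psi>0\}$ be given by Lemma \ref{lem:prop}. Choose $B\supset Q$ and $\e<\min_Q\tilde\Psi$. By \eqref{eq:sand}, the lemma applies to the initial values $\cS_{h_*-s/K}\,g_N$. The time shift $s/K$ tends to zero and is absorbed by the neighborhood. The set $\{w<0\}$ is treated in the same way.
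\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:bias}}

Let $\Pi$ be the projection of $\R$ onto $[\a_1,\a_2]$. By Theorem \ref{thm:lin}, the probability that $\Pi U(t_N,v)\ne U(t_N,v)$ is smaller than any power of $N$. Hence $N^\de\{\Pi U(t_N)-\a_*\}$ has the same limit as $\psi_N$. Moreover, by Theorem \ref{thm:short} and \eqref{eq:lip},
\begin{equation}\label{eq:first}
U(t_N+h)-\cS_h\Pi U(t_N)\prec N^{-1/4},\qquad h\le2h_*.
\end{equation}

We need a similar estimate at later times. The solutions of $\dot\rho=Kf(\rho)$ started from $0$ and $1$ approach $\a_1$ and $\a_2$ at an exponential rate proportional to $K$. By comparison and Theorem \ref{thm:short} with $h=h_*$, there is $\gamma\in(0,1/4]$ such that $U(t)-\Pi U(t)\prec N^{-\gamma}$ for all $t\ge h_*$. Fix $h_2\in(0,h_*]$ with $\La\k h_2\le\gamma/2$. Then Theorem \ref{thm:short} and \eqref{eq:lip} give
\begin{equation}\label{eq:later}
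U(t+h)-\cS_h\Pi U(t)\prec N^{-\gamma/2},\qquad t\ge h_*,\ h\le h_2.
\end{equation}
The Lipschitz constants in $v$ of all functions in \eqref{eq:first} and \eqref{eq:later} are bounded by a fixed power of $N$. By a union bound over a grid, these differences tend to zero locally uniformly in $v$, in probability, for each choice of the times.

By Skorokhod's theorem, we may realize the processes so that $N^\de\{\Pi U(t_N)-\a_*\}\to\psi$ in $E_p$ almost surely. In case (1) of Theorem \ref{thm:lin}, we set $\Psi=\si^{-1}P_{h_*}\psi$. This field has covariance $P_{2t_*}$, and $t_N+h_*=t_*$. In case (2), $\tilde\Psi\equiv w\equiv\operatorname{sgn}\theta$, and $t_N+h_*\to2/(a\k)$. In either case, denote the limit of $t_N+h_*$ by $t^\circ$.

Fix $t$. We will use \eqref{eq:first} and \eqref{eq:later} for finitely many pairs of times. Every subsequence has a further subsequence along which these errors tend to zero locally uniformly almost surely, so we may argue with a fixed realization.

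For $t\le t_N$, the claim is part of Theorem \ref{thm:lin}. For $t_N\le t$ and $t<t^\circ$, it follows from \eqref{eq:first} and Proposition \ref{prop:gen}(1). In case (1), the claim for $t=t_*$ follows from Proposition \ref{prop:gen}(2). For $t\in(t^\circ,t^\circ+h_*/2]$, Proposition \ref{prop:gen}(3) gives
\begin{equation}\label{eq:ind}
\begin{aligned}
&U(t)\to\a_2\quad\text{locally uniformly in }\{w(t-t^\circ)>0\},\\
&U(t)\to\a_1\quad\text{locally uniformly in }\{w(t-t^\circ)<0\}.
\end{aligned}
\end{equation}

Suppose that \eqref{eq:ind} holds at some time $t>t^\circ$. Apply Lemma \ref{lem:prop} to the solution $w(t-t^\circ+\cdot)$ and to $g_N=\Pi U(t)$. Together with \eqref{eq:later}, this shows \eqref{eq:ind} at time $t+h$ for $0<h\le h_2$. Since $h_2$ is a constant, any time is reached in finitely many steps. Bounded convergence now proves the first assertion of Theorem \ref{thm:main} and the corresponding assertions of Theorem \ref{thm:bias}.

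It remains to show that $\Ga_t$ is a null set. On the torus, write $\Psi=\xi_0+\Psi'$, where $\xi_0=\int\Psi\,dv$ is a nondegenerate Gaussian variable independent of $\Psi'$. Let $w'$ solve \eqref{eq:LS} with $w'(0)=\Psi'$. Then $\Ga_t=\{w'(t)=-\xi_0\}$. Thus $P(v\in\Ga_t)=0$ for every $v$, and Fubini's theorem gives the claim. This is a probabilistic form of the familiar fact that only countably many level sets can fatten.

On $\R^2$, zero is almost surely a regular value of $\Psi$, and all components of $\{\Psi\ne0\}$ are bounded, by the crossing estimates of \cite{BG}. Hence, for every $R$, some closed nodal curve surrounds the disk of radius $(R^2+2t)^{1/2}$ centered at the origin. It contains only finitely many other nodal curves. By Grayson's theorem \cite{Gr} and the avoidance principle, all these curves evolve smoothly and stay disjoint until each shrinks to a point. At time $t$, the outer curve still surrounds the disk of radius $R$.

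For a nodal domain inside the outer curve, let $\tilde w$ be the solution of \eqref{eq:LS} started from the truncated signed distance to its boundary, taken positive inside. Then $\{\tilde w(t)>0\}$ is the region bounded by the evolved boundary curves. By comparison, $\tilde w\le w$ if $\Psi>0$ on that domain, and $\tilde w\le-w$ otherwise. Within the disk of radius $R$, the set $\Ga_t$ is therefore contained in finitely many smooth curves and points.

Finally, $\int\fa\,d\a^N(t)-\int\fa\,U^N(t)\,dv\to0$ uniformly in the configuration for $\fa\in C_c(\D)$. This gives the convergence of the empirical measures and completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BSS} G.\ Barles, H.M.\ Soner and P.E.\ Souganidis, Front propagation and phase field theory, SIAM J.\ Control Optim.\ {\bf 31} (1993), 439--469.

\bibitem{BS} G.\ Barles and P.E.\ Souganidis, A new approach to front propagation problems: theory and applications, Arch.\ Rational Mech.\ Anal.\ {\bf 141} (1998), 237--296.

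\bibitem{BG} V.\ Beffara and D.\ Gayet, Percolation of random nodal lines, Publ.\ Math.\ IH\'ES {\bf 126} (2017), 131--176.

\bibitem{CGG} Y.-G.\ Chen, Y.\ Giga and S.\ Goto, Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations, J.\ Differential Geom.\ {\bf 33} (1991), 749--786.

\bibitem{DL} B.\ Dagallier and C.\ Landim, Critical dynamical fluctuations in reaction-diffusion processes, arXiv:2505.20008.

\bibitem{DFL} A.\ De Masi, P.A.\ Ferrari and J.L.\ Lebowitz, Reaction-diffusion equations for interacting particle systems, J.\ Stat.\ Phys.\ {\bf 44} (1986), 589--644.

\bibitem{DOPT} A.\ De Masi, E.\ Orlandi, E.\ Presutti and L.\ Triolo, Glauber evolution with Kac potentials III. Spinodal decomposition, Nonlinearity {\bf 9} (1996), 53--114.

\bibitem{DPPV} A.\ De Masi, A.\ Pellegrinotti, E.\ Presutti and M.E.\ Vares, Spatial patterns when phases separate in an interacting particle system, Ann.\ Probab.\ {\bf 22} (1994), 334--371.

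\bibitem{DP} A.\ De Masi and E.\ Presutti, {\it Mathematical Methods for Hydrodynamic Limits}, Lecture Notes in Math.\ {\bf 1501}, Springer, 1991.

\bibitem{ESS} L.C.\ Evans, H.M.\ Soner and P.E.\ Souganidis, Phase transitions and generalized motion by mean curvature, Comm.\ Pure Appl.\ Math.\ {\bf 45} (1992), 1097--1123.

\bibitem{ES} L.C.\ Evans and J.\ Spruck, Motion of level sets by mean curvature I, J.\ Differential Geom.\ {\bf 33} (1991), 635--681.

\bibitem{FLS} T.\ Funaki, C.\ Landim and S.\ Sethuraman, Linear fluctuation of interfaces in Glauber-Kawasaki dynamics, arXiv:2412.04015.

\bibitem{FMST} T.\ Funaki, P.\ van Meurs, S.\ Sethuraman and K.\ Tsunoda, Motion by mean curvature from Glauber-Kawasaki dynamics with speed change, arXiv:2202.13286.

\bibitem{FT} T.\ Funaki and K.\ Tsunoda, Motion by mean curvature from Glauber-Kawasaki dynamics, J.\ Stat.\ Phys.\ {\bf 177} (2019), 183--208.

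\bibitem{G94} G.\ Giacomin, Phase separation and random domain patterns in a stochastic particle model, Stochastic Process.\ Appl.\ {\bf 51} (1994), 25--62.

\bibitem{G95} G.\ Giacomin, Onset and structure of interfaces in a Kawasaki+Glauber interacting particle system, Probab.\ Theory Related Fields {\bf 103} (1995), 1--24.

\bibitem{Gr} M.A.\ Grayson, The heat equation shrinks embedded plane curves to round points, J.\ Differential Geom.\ {\bf 26} (1987), 285--314.

\bibitem{HLR} M.\ Hairer, K.\ L\^e and T.\ Rosati, The Allen-Cahn equation with generic initial datum, Probab.\ Theory Related Fields {\bf 186} (2023), 957--998.

\bibitem{JM} M.\ Jara and O.\ Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

\bibitem{KS} M.A.\ Katsoulakis and P.E.\ Souganidis, Interacting particle systems and generalized evolution of fronts, Arch.\ Rational Mech.\ Anal.\ {\bf 127} (1994), 133--157.

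\bibitem{L} T.M.\ Liggett, {\it Interacting Particle Systems}, Springer, 1985.

\end{thebibliography}
\end{document}
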